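\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\G{\mathbb{G}}
\def\HH{\mathbb{H}}
\def\Af{\mathbb{A}^{\infty}}
\def\Zhat{\widehat{\Z}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
\def\Frob{\mathrm{Frob}}
\def\diag{\mathrm{diag}}
\def\Htw{\widetilde{H}}
\def\Pbar{\overline{P}}
\def\Ubar{\overline{U}}
\def\TT{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hecke operators and completed cohomology below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
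\maketitle

{\scriptsize
\tableofcontents
}

\section{Introduction}

Fix a prime $p$, write $\F=\overline{\F}_p$, and let $K\subset\GL_n(\Zhat)$ be a subgroup containing the principal congruence subgroup $K(N)$. The cohomology $H^d(Y(K),\F)$ of the associated arithmetic quotient is a finite sum of cohomology groups of congruence subgroups of $\SL_n(\Z)$. It carries commuting Hecke operators $T_{\ell,k}$, for $0\le k\le n$ and $\ell\nmid Np$. A semisimple representation $\rho:G_{\Q}\to\GL_n(\F)$ is \emph{attached} to an eigenclass with eigenvalues $a(\ell,k)$ if, for all $\ell\nmid Np$, it is unramified at $\ell$ and
\[
\sum_{k=0}^n(-1)^k\ell^{k(k-1)/2}a(\ell,k)X^k=\det(1-\rho(\Frob_\ell)X),\tag{$\star$}
\]
with $\Frob_\ell$ the arithmetic Frobenius. Such representations were predicted by Ash~\cite{Ash} and constructed by Scholze~\cite{Scholze}. Calegari and Emerton~\cite{CE} proved that, for $n\ge 2d+6$, they are all twists of $1\oplus\omega\oplus\dots\oplus\omega^{n-1}$, where $\omega$ is the mod-$p$ cyclotomic character. We find the exact range in which this holds.

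\begin{theorem}\label{thm:hecke}
Let $n\ge2$.
\begin{enumerate}
\item If $n\ge d+2$, then every eigenclass in $H^d(Y(K),\F)$ has attached to it a representation
\[
\chi\otimes(1\oplus\omega\oplus\dots\oplus\omega^{n-1}),
\]
where $\chi$ is a character of conductor dividing $N$.
\item If $n=d+1$, then for every $p$ there are a level $K$ and an eigenclass in $H^d(Y(K),\F)$ whose attached representation is not a twist of $1\oplus\omega\oplus\dots\oplus\omega^{n-1}$.
\end{enumerate}
\end{theorem}

The other main theorem of~\cite{CE} concerns completed homology. Let $\Gamma_n(M)\subset\SL_n(\Z)$ be the principal congruence subgroup of level $M$. For a tame level $N$ prime to $p$, put
\[
\Htw_{d,n}(A)=\varprojlim_k H_d(\Gamma_n(Np^k),A),\qquad
\Htw^d_n(A)=\varinjlim_k H^d(\Gamma_n(Np^k),A).
\]
It is shown in~\cite{CE}, without an explicit range, that $\Htw_{d,n}(\Z_p)$ is finitely generated and independent of $n$ once $n$ is large. Here too the exact range is $n\ge d+2$.

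\begin{theorem}\label{thm:stable}
Let $p$ be any prime and $N$ any tame level.
\begin{enumerate}
\item Let $A=\Z_p$ or $\F_p$. If $n\ge d+2$, then $\Htw_{d,n}(A)$ is a finitely generated $A$-module on which $\SL_n(\Q_p)$ acts trivially. The map $\Htw_{d,n}(A)\to\Htw_{d,n+1}(A)$ is bijective for $n\ge d+2$ and surjective for $n=d+1$.
\item If $n=d+1\ge2$, then $\Htw_{d,n}(\F_p)$ is infinite and $\SL_n(\Q_p)$ acts on it non-trivially. In particular, the map to $\Htw_{d,n+1}(\F_p)$ is not injective.
\end{enumerate}
\end{theorem}

\begin{example}
Take $N=1$. The stable groups are described through $K$-theory in~\cite{Cal} (see also~\cite{RW}), and that description is now valid for all $n\ge d+2$. For instance, if $p\ge3$, then \cite[Theorem~0.2]{Cal} gives $\Htw_{2,n}(\Z_p)\simeq\Z_p$ for every $n\ge4$, whereas $\Htw_{2,3}(\F_p)$ is infinite.
\end{example}

\begin{remark}
The best earlier range known to us is $n\ge2d+1$. It comes from Iwasa's pro-stability theorem~\cite{Iwasa}, applied to the powers of an ideal of $\Z$. Completion is essential for our range, since the $\F_2$-homology of $\GL_n(\Z)$ itself does not stabilize with slope greater than $2/3$~\cite{Wang}.
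\end{remark}

The condition $n\ge d+2$ says that $d$ is less than the rank of $\SL_n$, and in this form the triviality of the action is a general fact. Let $G$ be a simply connected, $\Q$-almost simple group over $\Q$. Equivalently, $G=\mathrm{Res}_{F/\Q}G'$ for a simply connected, absolutely almost simple group $G'$ over a number field $F$. For compact open $K\subset G(\Af)$ put $\Gamma_K=G(\Q)\cap K$, and define
\[
\Pi^d(A)=\varinjlim_K H^d(\Gamma_K,A),\qquad
\Htw^d(K^p,A)=\varinjlim_{K_p}H^d(\Gamma_{K^pK_p},A).
\]
Define $\Htw_d(K^p,A)$ to be the corresponding inverse limit in homology.

\begin{theorem}\label{thm:rank}
Let $G$ have $\Q$-rank $r\ge1$, let $d<r$, and let $A$ be a finite abelian group.
\begin{enumerate}
\item The group $G(\Af)$ acts trivially on $\Pi^d(A)$.
\item For all $p$ and $K^p$, the group $\Htw^d(K^p,\F_p)$ is finite, the $\Z_p$-module $\Htw_d(K^p,\Z_p)$ is finitely generated, and $G(\Q_p)$ acts trivially on both.
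\item If $K=K^\ell K_\ell$ with $K_\ell$ hyperspecial and $\ell\nmid\#A$, then every Hecke operator $T$ at $\ell$ satisfies $(T-\deg T)^{d+1}=0$ on $H^d(\Gamma_K,A)$.
\end{enumerate}
\end{theorem}

Since $\Pi^1(A)$ is the group of continuous homomorphisms from the congruence kernel to $A$, the case $d=1$ of (1) also follows from Raghunathan's theorem~\cite{Rag} that this kernel is central when $r\ge2$. Theorem~\ref{thm:rank} is an analogue of that theorem in every degree below the rank.

\begin{remark}
The proof of Theorem~\ref{thm:rank} starts from the fact, already used in~\cite{CE}, that a unipotent radical contributes nothing to completed cohomology. The new step is to cover $G(\Q_S)$, for $S$ a finite set of primes, by open Bruhat cells indexed by the rational Tits building, and on each cell to exchange a parabolic subgroup for its opposite. The building has been used below the rank by Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau~\cite{ABFG} to bound the growth of homology. Bader and Sauer (see~\cite{BS}) prove vanishing theorems in the same range for unitary coefficients.

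The stability in Theorem~\ref{thm:stable} is deduced from Suslin's theorem on Volodin spaces~\cite{Suslin}; these spaces are also the tool of~\cite{Iwasa}. The counterexamples in degree $n-1$ are Eisenstein classes of the kind introduced by Sczech~\cite{Sczech} and Nori~\cite{Nori} (see also~\cite{BCG}). That Betti numbers in this degree are unbounded was also shown by Avramidi and Nguyen-Phan~\cite{ANP}.
\end{remark}

\section{Arithmetic Quotients}

\subsection{Completed cohomology}
Let $\G$ be either $\GL_n$ or a group $G$ as in Theorem~\ref{thm:rank}. Put $\G(\Q)^+=\G(\Q)\cap\G(\R)^0$, and let $X$ be the quotient of $\G(\R)^0$ by a maximal compact subgroup. We write $C(Z,A)$ for the locally constant $A$-valued functions on a space $Z$. The quotient $Y(K)=\G(\Q)^+\backslash(X\times\G(\Af)/K)$ is regarded as an orbifold, so that
\[
H^d(Y(K),A)=H^d\bigl(\G(\Q)^+,C(\G(\Af)/K,A)\bigr).
\]
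For $\G=G$ this is $H^d(\Gamma_K,A)$, by strong approximation and Shapiro's lemma. In either case we write $\Pi^d(A)$ for the direct limit over $K$. It is a smooth representation of $\G(\Af)$ under right translation.

The direct limit over $K$ of the standard cochain complexes is a complex of smooth representations of $\G(\Af)$. Its terms are coinduced on restriction to any compact open subgroup. Taking invariants under a compact subgroup $L$ therefore gives a spectral sequence
\begin{equation}\label{eq:ss1}
H^i(L,\Pi^j(A))\Longrightarrow\varinjlim_{K\supset L}H^{i+j}(Y(K),A).
\end{equation}
For $L=K^p$, it is $\G(\Q_p)$-equivariant. For $L=K$ open, write $KgK=\coprod g_iK$. The Hecke operator $T(g)=\sum g_i$, of degree $\#\{g_i\}$, is an endomorphism of the functor of $K$-invariants, and so acts on~\eqref{eq:ss1}. The operator $T_{\ell,k}$ is $T(g)$ for $g=\diag(\ell,\dots,\ell,1,\dots,1)\in\GL_n(\Q_\ell)$, with $k$ entries equal to $\ell$. In the same way as~\eqref{eq:ss1}, one obtains
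\begin{equation}\label{eq:ss2}
H^i(K_p,\Htw^j(K^p,A))\Longrightarrow H^{i+j}(Y(K^pK_p),A).
\end{equation}

\begin{lemma}\label{lem:finite}
If $K_p$ acts trivially on $\Htw^j(K^p,\F_p)$ for all $j\le d$, then these groups are finite.
\end{lemma}

\begin{proof}
Arithmetic groups are of type $FP_\infty$~\cite{BoS}, so the abutment of~\eqref{eq:ss2} is finite. The groups $H^i(K_p,\F_p)$ are finite by~\cite{Lazard}. By induction the rows $j<d$ are finite, and hence so is $E_2^{0,d}=\Htw^d(K^p,\F_p)$.
\end{proof}

Let $S$ be a finite set of primes, let $\Q_S=\prod_{\ell\in S}\Q_\ell$, and write $H_S=H(\Q_S)$ for a $\Q$-variety $H$. Suppose that $H$ is a linear algebraic group and that $\Lambda$ is an $S$-arithmetic subgroup which is dense in $H_S$. Then there is an $H_S$-equivariant isomorphism (compare~\cite{Hill})
\begin{equation}\label{eq:hill}
\varinjlim_L H^j(\Lambda\cap L,A)=\varinjlim_L H^j(\Lambda,C(H_S/L,A))\xrightarrow{\ \sim\ }H^j(\Lambda,C(H_S,A)),
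\end{equation}
where $L$ runs over the compact open subgroups of $H_S$. Indeed, fix one such subgroup $L_0$. By Shapiro's lemma, the last group is $H^j(\Lambda\cap L_0,C(L_0,A))$. The module $C(L_0,A)$ is the union of the $C(L_0/L,A)$, and $\Lambda\cap L_0$ is of type $FP_\infty$.

\subsection{Unipotent groups}

\begin{lemma}\label{lem:unip}
Let $U$ be a unipotent $\Q$-group, $\Lambda$ an $S$-arithmetic subgroup, and $Z$ a disjoint union of profinite sets. Suppose that $A$ is killed by an integer $m$ whose prime factors lie in $S$. Then $H^j(\Lambda,C(U_S\times Z,A))$ is $C(Z,A)$ for $j=0$ and vanishes for $j>0$.
\end{lemma}

\begin{proof}
Choose a central subgroup $U'\simeq\G_a$. As a $U'$-variety, $U$ is $U'\times U/U'$. By the Hochschild--Serre spectral sequence for $\Lambda\cap U'$ and induction on the dimension, it is enough to treat $U=\G_a$. After scaling, $\Lambda=\Z[1/S]$. We may also assume that $Z$ is profinite.

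By Shapiro's lemma, the cohomology is then the kernel and cokernel of the operator $f(x,z)\mapsto f(x+1,z)-f(x,z)$ on $C(\prod_{\ell\in S}\Z_\ell\times Z,A)$. The kernel is $C(Z,A)$. The operator is onto, because if $f$ has period $q$ in $x$, then $\sum_{0\le i<x}f(i,z)$ has period $qm$.
\end{proof}

Taking $Z$ to be a point and using~\eqref{eq:hill}, we obtain
\begin{equation}\label{eq:unip}
\varinjlim_L H^j(\Lambda\cap L,A)=0\qquad(j>0).
\end{equation}

\begin{lemma}\label{lem:div}
Suppose that a group in which every element has roots of all orders acts on a $\Z/m$-module, and acts trivially on the graded pieces of a finite filtration. Then the action is trivial.
\end{lemma}

\begin{proof}
If the filtration has $c$ steps, then every element $u$ satisfies $(u-1)^c=0$. By the binomial theorem, $u^{m\cdot c!}$ acts trivially, and every element is of this form.
\end{proof}

\section{Triviality for \texorpdfstring{$d<r$}{d<r}}

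In this section $G$, $r$ and $A$ are as in Theorem~\ref{thm:rank}. We refer to~\cite[\S21]{Borel} for the structure theory over $\Q$. Fix a maximal split torus and a minimal parabolic $\Q$-subgroup $B$ containing it. Let $\Delta$ be the set of simple roots and $W$ the Weyl group. For $I\subset\Delta$, let $P_I=U_IM_I$ be the standard parabolic subgroup and $\Pbar_I=\Ubar_IM_I$ its opposite, so that $P_\emptyset=B$ and $P_\Delta=G$. Multiplication $U_I\times\Pbar_I\to G$ is an open immersion. Its image $\Omega_I=P_I\Pbar_I$ grows with $I$. The unipotent group
\[
\Theta=\bigcap_{I\subsetneq\Delta}\Ubar_I
\]
is non-trivial, because the relative root system is irreducible and its lowest root involves every simple root.

Fix an embedding of $G$ in some $\GL_m$. Put $R=\Z[1/S]$, and $H(R)=H(\Q)\cap\GL_m(R)$ for subgroups $H\subset G$. We take $S$ so large that:
\begin{enumerate}
\item[(i)] $S$ contains the primes dividing $\#A$;
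\item[(ii)] $G(\Q)=G(R)B(\Q)$;
\item[(iii)] $P_I(R)=U_I(R)M_I(R)$ for all $I$.
\end{enumerate}
Condition (ii) holds for large $S$ because $G(\Z)\backslash G(\Q)/B(\Q)$ is finite. Condition (iii) holds once $S$ contains the primes in the denominators of the projections $P_I\to M_I$. By strong approximation and~\eqref{eq:hill},
\[
\Pi^d(A)=\varinjlim_S\Pi^d_S,\qquad\text{where}\quad \Pi^d_S=H^d(G(R),C(G_S,A)).
\]

Consider a system of subgroups $\Lambda_I\subset G(R)$ and $\Lambda_I$-stable subspaces $Z_I\subset G_S$, indexed by $I\subsetneq\Delta$ and increasing with $I$. Order $\Delta$, and form the double complex whose $k$th column, for $0\le k\le r-1$, is
\[
\bigoplus_{\#I=r-1-k}C^\bullet\bigl(\Lambda_I,C(Z_I,A)\bigr).
\]
Here $C^\bullet$ denotes standard cochains, and the horizontal differential is the alternating sum of the restrictions. Write $\HH^d(\Lambda_\bullet,Z_\bullet)$ for the total cohomology. It is contravariant for inclusions of systems, and restriction to the zeroth column gives a map $\Pi^d_S\to\HH^d(\Lambda_\bullet,Z_\bullet)$. The main point is the following.

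\begin{prop}\label{prop:inject}
For $d<r$, the map $\Pi^d_S\to\HH^d(\Pbar_\bullet(R),\Pbar_{\bullet,S})$ is injective.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:rank}(1) and (2)]
The map in Proposition~\ref{prop:inject} commutes with right translation by $\Theta_S$. By Lemma~\ref{lem:unip} and Hochschild--Serre,
\[
H^j\bigl(\Pbar_I(R),C(\Pbar_{I,S},A)\bigr)=H^j\bigl(\Pbar_I(R)/\Ubar_I(R),C(\Ubar_{I,S}\backslash\Pbar_{I,S},A)\bigr).
\]
The group $\Theta_S$ lies in the normal subgroup $\Ubar_{I,S}$ of $\Pbar_{I,S}$, so it acts trivially here. Thus it acts trivially on the graded pieces of the filtration of $\HH^d$ by columns. By Lemma~\ref{lem:div} it acts trivially on $\HH^d$, and hence on $\Pi^d_S$.

Now $G(\Q_\ell)=\prod_{v\mid\ell}G'(F_v)$, and $\Theta(\Q_\ell)$ contains non-trivial unipotent elements of each factor. By the theorems of Tits and Platonov \cite[\S7.2]{PR}, every proper normal subgroup of the isotropic, simply connected group $G'(F_v)$ is central. Hence $\Theta(\Q_\ell)$ generates $G(\Q_\ell)$ as a normal subgroup, and $G_S$ acts trivially on $\Pi^d_S$. Letting $S$ grow, we find that each $G(\Q_\ell)$ acts trivially on $\Pi^d(A)$. Since this representation is smooth, (1) follows.

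By (1), the group $G(\Q_p)$ acts trivially on the rows $j<r$ of~\eqref{eq:ss1} for $L=K^p$. By Lemma~\ref{lem:div}, the group $\Theta(\Q_p)$ acts trivially on $\Htw^d(K^p,A)$, and therefore so does $G(\Q_p)$. Lemma~\ref{lem:finite} shows that $\Htw^d(K^p,\F_p)$ is finite. Finally, $\Htw_d(K^p,\Z_p)$ is the Pontryagin dual of $\varinjlim_a\Htw^d(K^p,\Z/p^a)$. The action on this limit is trivial, and its $p$-torsion is a quotient of $\Htw^d(K^p,\F_p)$. Nakayama's lemma now gives (2).
\end{proof}

It remains to prove Proposition~\ref{prop:inject}. Let $\TT$ be the Tits building of $G$ over $\Q$. Its simplices are the cosets $\sigma=\gamma P_I(\Q)$ with $I\subsetneq\Delta$, and such a simplex has dimension $r-1-\#I$. Attach to $\sigma$ the open set $\Omega_\sigma=\gamma\,\Omega_{I,S}\subset G_S$. Passing to a face of $\sigma$ enlarges $\Omega_\sigma$. So, for each $g\in G_S$,
\[
\TT_g=\{\sigma: g\in\Omega_\sigma\}
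\]
is a subcomplex of $\TT$. It is a variant of the complex opposite a chamber, studied by Abramenko~\cite{Abr}. Because $\Q$ is infinite, its connectivity follows from the Solomon--Tits argument and general position.

\begin{lemma}\label{lem:generic}
The complex $\TT_g$ is non-empty, and its reduced homology vanishes in degrees at most $r-2$.
\end{lemma}

\begin{proof}
Give $G(\Q)$ the Zariski topology. If $H\subset G$ is a connected $\Q$-subgroup, then $H(\Q)$ is Zariski dense in $H$ \cite[18.3]{Borel}, also after extending scalars to $\Q_\ell$. In particular, $H(\Q)$ is irreducible. An open subvariety of $G_{\Q_\ell}$ meets $G(\Q)$ in an open set, as one sees by expanding equations in a $\Q$-basis of $\Q_\ell$. Hence
\[
O=\{\gamma\in G(\Q):\gamma^{-1}g\in\Omega_{\emptyset,S}\}
\]
is open and non-empty. It is stable under right multiplication by $B(\Q)$, and $O/B(\Q)$ is the set of chambers of $\TT_g$.

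Every simplex $\gamma P_I(\Q)$ of $\TT_g$ is a face of such a chamber. To see this, write $\gamma^{-1}g=xy$ with $x\in P_{I,S}$ and $y\in\Ubar_{I,S}$. For each $\ell\in S$, the condition $b^{-1}x_\ell\in\Omega_\emptyset(\Q_\ell)$ defines a non-empty open set of elements $b\in P_I(\Q)$. If $b$ lies in all of these sets, then $\gamma b\in O$.

We claim next that, for every $w\in W$, the closure of $B(\Q)wB(\Q)$ contains $1$. For the reflection in a simple root $\alpha$, this double coset is $P_{\{\alpha\}}(\Q)\smallsetminus B(\Q)$, which is dense in $P_{\{\alpha\}}(\Q)$. In general it is a product of such double cosets, taken along a reduced expression for $w$, and the claim follows.

Now let $D=\gamma B(\Q)$ be a chamber of $\TT_g$, and let $w_0\in W$ be the longest element. The chambers opposite $D$ are the $\gamma uw_0B(\Q)$ with $u\in U_\emptyset(\Q)$. The apartment through $D$ and such a chamber consists of the $\gamma uwB(\Q)$ with $w\in W$. For each $w$, the open neighbourhood $\gamma^{-1}O$ of $1$ meets $B(\Q)wB(\Q)=U_\emptyset(\Q)wB(\Q)$, by the claim. So the condition $\gamma uw\in O$ defines a non-empty open set of $u$. Intersect these sets over $w$, and recall that $(u,b)\mapsto uw_0b$ is an open immersion $U_\emptyset\times B\to G$. We conclude that the chambers opposite $D$ which span with $D$ an apartment contained in $\TT_g$ correspond to a non-empty open subset of $G(\Q)$.

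A cycle in $\TT_g$ of dimension at most $r-2$ is supported on the boundaries of finitely many chambers $D_1,\dots,D_s$ of $\TT_g$. By irreducibility, a single chamber $D_0$ has the above property for every $D_i$. The support of the cycle is at distance less than $\pi$ from the barycentre of $D_0$. Geodesic contraction to that point takes place inside the apartments through $D_0$ and the $D_i$, and thus inside $\TT_g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inject}]
Let $\Z_\sigma$ be the constant sheaf $\Z$ on $\Omega_\sigma$, extended by zero to $G_S$. Consider the complex of sheaves
\[
\bigoplus_{\dim\sigma=r-1}\Z_\sigma\longrightarrow\dots\longrightarrow\bigoplus_{\dim\sigma=0}\Z_\sigma\longrightarrow\Z\longrightarrow0.
\]
Its stalk at $g$ is the augmented chain complex of $\TT_g$, so it is exact by Lemma~\ref{lem:generic}. Every open subset of $G_S$ is a disjoint union of profinite sets, so taking sections over it is an exact functor. Thus all the terms are projective sheaves. Applying $\Hom(-,A)$ therefore gives an exact sequence of $G(R)$-modules
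\[
0\longrightarrow C(G_S,A)\longrightarrow\mathcal{C}^0\longrightarrow\dots\longrightarrow\mathcal{C}^{r-1},
\qquad \mathcal{C}^k=\prod_{\dim\sigma=k}C(\Omega_\sigma,A).
\]
The cone of $C(G_S,A)\to\mathcal{C}^\bullet$ has cohomology only in degree $r-1$. Hence, for $d\le r-1$, the group $\Pi^d_S$ injects into the hypercohomology $H^d(G(R),\mathcal{C}^\bullet)$.

By (ii), the group $G(R)$ is transitive on the simplices of each type. So Shapiro's lemma, applied to each $\mathcal{C}^k$, shows that evaluation at the faces of the standard chamber identifies this hypercohomology with $\HH^d(P_\bullet(R),\Omega_{\bullet,S})$. Thus the top arrow is injective in the commutative square of restriction maps
\[
\begin{array}{ccc}
\Pi^d_S&\longrightarrow&\HH^d(P_\bullet(R),\Omega_{\bullet,S})\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\HH^d(\Pbar_\bullet(R),\Pbar_{\bullet,S})&\longrightarrow&\HH^d(M_\bullet(R),\Pbar_{\bullet,S}).
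\end{array}
\]

We have $\Omega_{I,S}=U_{I,S}\times\Pbar_{I,S}$. By (iii) and Lemma~\ref{lem:unip}, inflation is an isomorphism
\[
H^j\bigl(M_I(R),C(\Pbar_{I,S},A)\bigr)\xrightarrow{\ \sim\ }H^j\bigl(P_I(R),C(\Omega_{I,S},A)\bigr).
\]
Restriction is a left inverse to it, and so is an isomorphism too. The right arrow of the square is therefore induced by a quasi-isomorphism on each column, and is bijective. It follows that the left arrow is injective.
\end{proof}

\section{Stability for \texorpdfstring{$n\ge d+2$}{n at least d+2}}

In this section cohomology has coefficients in $\F_p$ unless others are shown. The letter $M$ runs over the levels $Np^k$ with $k\ge1$, and direct limits are taken over $k$.

\begin{prop}\label{prop:rel}
For $i\le n-2$, one has $\varinjlim H^i(\Gamma_n(M),\Gamma_{n-1}(M))=0$.
\end{prop}

The same vanishing follows with coefficients in $\Z/p^a$, and then in $\Q_p/\Z_p$. So, for these coefficients, $\Htw^i_n\to\Htw^i_{n-1}$ is injective for $i\le n-2$ and bijective for $i\le n-3$. Pontryagin duality, together with Theorem~\ref{thm:rank}(2) for $G=\SL_n$, then gives Theorem~\ref{thm:stable}(1).

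We recall Volodin's spaces. For a ring $R$ and a partial order $\sigma$ on $\{1,\dots,n\}$, let $U^\sigma(R)$ be the group of matrices with $1$ on the diagonal whose $(i,j)$ entry vanishes unless $i\le_\sigma j$. Let $V_n(R)$ be the simplicial set of those tuples $(g_0,\dots,g_k)$ in the elementary group $E_n(R)$ which lie in one left coset of some $U^\sigma(R)$. It is connected, and $E_n(R)$ acts on it on the left. For $R=\Z$ or $\Z/M$, one has $E_n(R)=\SL_n(R)$.

\begin{theorem}[{Suslin \cite[Theorem~4.1]{Suslin}}]\label{thm:suslin}
Let $R$ have stable rank $s$, normalized so that fields have stable rank $1$. Let $n\ge3$ and $i\ge2$. Then $\pi_{i-1}V_n(R)\to\pi_{i-1}V_{n+1}(R)$ is surjective for $n\ge s+i-1$ and bijective for $n\ge s+i$.
\end{theorem}

The stable ranks of $\Z$ and $\Z/M$ are $2$ and $1$. For $n\ge4$, the relative Hurewicz theorem therefore gives
\begin{align}
H^i(V_n(\Z),V_{n-1}(\Z))&=0\qquad(i\le n-3),\label{eq:global}\\
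H^i(V_n(\Z/M),V_{n-1}(\Z/M))&=0\qquad(i\le n-2).\label{eq:local}
\end{align}
The first of these has the following standard consequence.

\begin{lemma}\label{lem:voltriv}
If $n\ge4$ and $t\le n-3$, then $\SL_n(\Z)$ acts trivially on $H^t(V_n(\Z))$.
\end{lemma}

\begin{proof}
The group $\SL_n(\Z)$ is generated by the elementary matrices $x$ whose off-diagonal entry lies in the last row or last column. Let $(g_0,\dots,g_k)$ be a simplex of $V_{n-1}(\Z)$, lying in a coset of $U^\sigma(\Z)$. Then all the $g_i$ and $xg_i$ lie in one coset of $U^{\sigma'}(\Z)$, where $\sigma'$ extends $\sigma$ by making $n$ the least or the greatest element. So the inclusion $V_{n-1}(\Z)\to V_n(\Z)$ is homotopic to its composite with $x$. By~\eqref{eq:global}, this inclusion is injective on $H^t$.
\end{proof}

\begin{lemma}\label{lem:compare}
Reduction modulo $M$ induces an isomorphism onto equivariant cohomology
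\[
\varinjlim H^*(V_n(\Z/M))\xrightarrow{\ \sim\ }\varinjlim H^*_{\Gamma_n(M)}(V_n(\Z)).
\]
\end{lemma}

\begin{proof}
Let $V^\sigma(R)\subset V_n(R)$ consist of the simplices which lie in a coset of $U^\sigma(R)$. These finitely many invariant subcomplexes cover $V_n(R)$, and $V^\sigma\cap V^\tau=V^{\sigma\cap\tau}$. By Mayer--Vietoris, it suffices to prove the lemma for each $V^\sigma$.

The components of $V^\sigma(R)$ are contractible and are indexed by $\SL_n(R)/U^\sigma(R)$. The orbits of $\Gamma_n(M)$ on $\SL_n(\Z)/U^\sigma(\Z)$ are indexed by $\SL_n(\Z/M)/U^\sigma(\Z/M)$, so the map is bijective in degree zero. In degree $j>0$ the source vanishes. The target at level $M$ is a finite sum of copies of $H^j(U^\sigma(\Z)\cap\Gamma_n(M))$, one for each orbit, and the transition maps are sums of restriction maps. Its limit vanishes by~\eqref{eq:unip}, applied with $S=\{p\}$.
\end{proof}

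\begin{proof}[Proof of Proposition~\ref{prop:rel}]
The case $i=0$ is clear. For $n=3$ it is enough to see that $\Htw^1_3(\F_p)=0$. By the congruence subgroup property~\cite{BMS}, a homomorphism $\Gamma_3(M)\to\F_p$ extends to the closure of $\Gamma_3(M)$ in $\SL_3(\Zhat)$. The factors of this closure at $\ell\ne p$ are perfect or pro-$\ell$. So the homomorphism comes from the factor at $p$, and it dies in the limit.

Assume now that $n\ge4$. Writing $/\!/$ for homotopy quotients, consider the inclusions
\[
E'=V_{n-1}(\Z)/\!/\Gamma_{n-1}(M)\ \subset\ E''=V_n(\Z)/\!/\Gamma_{n-1}(M)\ \subset\ E=V_n(\Z)/\!/\Gamma_n(M).
\]
By Lemma~\ref{lem:compare} and~\eqref{eq:local}, we have $\varinjlim H^i(E,E')=0$ for $i\le n-2$. By~\eqref{eq:global}, we have $H^{i-1}(E'',E')=0$ in the same range. The exact sequence of the triple gives $\varinjlim H^i(E,E'')=0$ for $i\le n-2$.

There is a relative Serre spectral sequence
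\[
E_2^{s,t}=\varinjlim H^s\bigl(\Gamma_n(M),\Gamma_{n-1}(M);H^t(V_n(\Z))\bigr)\Longrightarrow\varinjlim H^{s+t}(E,E'').
\]
For $t\le n-3$ the coefficients are trivial, by Lemma~\ref{lem:voltriv}. As the groups are of type $FP_\infty$, it follows that $E_2^{s,t}=E_2^{s,0}\otimes H^t(V_n(\Z))$ for these $t$. Let $i\le n-2$, and suppose by induction that $E_2^{s,0}=0$ for $s<i$. The differentials into $E^{i,0}$ come from the terms $E^{i-a,a-1}$ with $2\le a\le i$. These vanish, since $a-1\le n-3$. So $E_2^{i,0}$ injects into the abutment, which is zero.
\end{proof}

\section{Hecke Operators}

Let $\Pi$ be a smooth representation on which $\G(\Af)$ acts through an abelian quotient. Each $h\in\G(\Af)$ then acts on $H^i(K,\Pi)$ through the coefficients alone, and we denote this operator by $\langle h\rangle$.

\begin{lemma}\label{lem:degree}
Suppose that $K=K^\ell K_\ell$ with $K_\ell$ hyperspecial, and that $\Pi$ is killed by an integer prime to $\ell$. Let $g=\lambda(\ell)$ for a cocharacter $\lambda$ of the reductive $\Z_\ell$-model defining $K_\ell$. Then $T(g)=\deg(T(g))\langle g\rangle$ on $H^i(K,\Pi)$.
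\end{lemma}

\begin{proof}
Let $K'=K\cap gKg^{-1}$, and let $g_*:H^i(K,\Pi)\to H^i(K',\Pi)$ be conjugation by $g$ followed by restriction. Then $T(g)=\mathrm{cor}\circ g_*$. Let $M$ be the centralizer of $\lambda$. The reduction of $K'_\ell$ modulo $\ell$ is a parabolic subgroup with Levi factor $M(\F_\ell)$. So the subgroup $L=K^\ell M(\Z_\ell)$ has pro-$\ell$ index in $K'$, and restriction from $K'$ to $L$ is injective. Since $g$ centralizes $L$, the classes $g_*x$ and $\langle g\rangle x$ have the same restriction to $L$. Hence $g_*=\mathrm{res}\circ\langle g\rangle$, and $T(g)=[K:K']\langle g\rangle$.
\end{proof}

By the Cartan decomposition, every double coset at $\ell$ contains such a $g$. For $\G=G$ and $d<r$, it follows that $T-\deg T$ kills the $d+1$ terms of total degree $d$ in~\eqref{eq:ss1}. This proves Theorem~\ref{thm:rank}(3).

For $\G=\GL_n$ we need two more lemmas. The first identifies the action on $\Pi^j$, and the second will control the conductor.

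\begin{lemma}\label{lem:det}
For $\G=\GL_n$ and $j\le n-2$, the action of $\GL_n(\Af)$ on $\Pi^j(\F)$ factors through
$\det:\GL_n(\Af)\to(\Af)^\times/\Q^\times_{>0}\simeq\Zhat^\times$.
\end{lemma}

\begin{proof}
The kernel of this map is $J=\GL_n(\Q)^+\SL_n(\Af)$. Restriction to identity components is a $J$-equivariant map
\[
e:\Pi^j(\F)\longrightarrow\varinjlim_M H^j(\Gamma_n(M),\F),
\]
where $M$ now runs over all levels and $\GL_n(\Q)^+$ acts on the target by conjugation.

The group $\SL_n(\Af)$ acts trivially on the target, by Theorem~\ref{thm:rank}(1). By Proposition~\ref{prop:rel}, applied at all tame levels, the target injects into $\varinjlim_MH^j(\Gamma_{n-1}(M),\F)$. The matrices $\diag(1,\dots,1,a)$ with $a\in\Q^\times_{>0}$ centralize $\SL_{n-1}$, so they also act trivially. Thus $J$ acts trivially on the target.

Since $J$ is normal, $e(g(hx-x))=0$ for all $h\in J$, $g\in\GL_n(\Zhat)$ and $x\in\Pi^j(\F)$. The class $hx-x$ has finitely many translates under $\GL_n(\Zhat)$, so they all vanish on the identity component of a single $Y(K(M))$. As $\GL_n(\Zhat)$ is transitive on components, $hx=x$.
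\end{proof}

\begin{lemma}\label{lem:conductor}
Let $K_\ell$ be the factor of $K(N)$ at $\ell$, and let $K^1_\ell=K_\ell\cap\SL_n(\Z_\ell)$. Let $\psi:\det K_\ell\to\F^\times$ be a character such that $\psi\circ\det$ occurs in the conjugation action of $K_\ell$ on $H^b(K^1_\ell,\F)$, for some $b\le n-2$. Then $\psi=1$, except possibly when $\ell=p$, $p\nmid N$ and $(p-1)\mid n$.
\end{lemma}

\begin{proof}
Suppose that $\ell\mid N$. Then $K_\ell$ is pro-$\ell$. If $\ell=p$, it has no non-trivial characters to $\F^\times$, and if $\ell\ne p$, then $b=0$.

Suppose that $\ell\nmid Np$, and let $Q$ be a Sylow $p$-subgroup of $K^1_\ell$, which is finite. Restriction to $Q$ is injective, so $\psi(\det z)=1$ for every $z\in K_\ell$ centralizing $Q$. An indecomposable summand of the $Q$-module $\Z_\ell^n$ has as its endomorphism ring the integers $\mathcal{O}$ of an unramified extension of $\Q_\ell$. Its rank over $\mathcal{O}$ is the degree of an irreducible character of $Q$, hence a power $p^s$. Letting $a\in\mathcal{O}^\times$ act on this summand, and trivially on a complement, gives a $z$ with determinant $\mathrm{Nm}(a)^{p^s}$. The norm maps onto $\Z_\ell^\times$, and $\F^\times$ has no $p$-torsion, so $\psi=1$.

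Finally, suppose that $\ell=p\nmid N$, and write $\psi(u)=\bar u^{\,a}$ with $a\in\Z/(p-1)$. Restrict to the pro-$p$ Iwahori subgroup of $\SL_n(\Z_p)$, which is a Sylow subgroup normalized by the Teichm\"uller torus $(\F_p^\times)^n$. Its quotients by principal congruence subgroups have central series, stable under the torus, with factors $\Z/p$ on which the torus acts trivially or by a root. By Hochschild--Serre, every weight of the torus in degree $b$ is then a sum of at most $b$ roots $e_i-e_j$. So $(a,\dots,a)$ is such a sum in $(\Z/(p-1))^n$. Since $2b<2n$, some index occurs at most once in the sum, and so $a\in\{0,\pm1\}$. Adding the coordinates gives $na=0$. Hence $a=0$ or $(p-1)\mid n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hecke}(1)}
By Hochschild--Serre for $K(N)\subset K$, the given eigenvalues occur at level $K(N)$ in some degree at most $d$. So we may assume that $K=K(N)$. By~\eqref{eq:ss1}, they occur in a subquotient of $H^i(K,\Pi^j(\F))$ for some $i$ and $j$ with $i+j\le n-2$.

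By Lemma~\ref{lem:det}, the operators $\langle h\rangle$ define a smooth action of $(\Af)^\times/\Q^\times_{>0}$ on this space, which therefore decomposes into generalized eigenspaces. The degree of $T_{\ell,k}$ is the Gaussian binomial coefficient $\binom{n}{k}_\ell$. By Lemma~\ref{lem:degree}, there are a character $\chi$ and a class $x\ne0$ such that
\[
\langle h\rangle x=\chi(\det h)x,\qquad a(\ell,k)=\binom{n}{k}_{\!\ell}\chi(\ell)^k,
\]
where in $\chi(\ell)$ we regard $\ell$ as an element of $\Q_\ell^\times$. By the $q$-binomial theorem, the left side of $(\star)$ is $\prod_{m=0}^{n-1}(1-\chi(\ell)\ell^mX)$.

It remains to bound the conductor. Fix any prime $\ell$, and for $z\in K_\ell$ let $c_z$ be the operator on $H^i(K,\Pi^j(\F))$ given by conjugation on the group alone. Inner automorphisms act trivially on cohomology, so $c_z\langle z\rangle=1$ and $c_zx=\chi(\det z)^{-1}x$. The subgroup $K^1_\ell$ acts trivially on $\Pi^j(\F)$, and $z$ is central in $K/K^1_\ell$. By Hochschild--Serre for $K^1_\ell\subset K$, the character $\chi^{-1}\circ\det$ therefore occurs in $H^b(K^1_\ell,\F)$ for some $b\le i$.

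By Lemma~\ref{lem:conductor}, either the conductor of $\chi$ divides $N$, or else $(p-1)\mid n$ and $\chi$ is a power of $\omega$ times a character of conductor dividing $N$. In the second case, twisting by $\omega$ does not change $1\oplus\omega\oplus\dots\oplus\omega^{n-1}$, so that power may be dropped. \qed

\section{Failure for \texorpdfstring{$n=d+1$}{n=d+1}}

Both sharpness statements come from the following classes. We include their construction, since we need the eigenvalues as well as the non-vanishing.

\begin{prop}\label{prop:eis}
Let $n\ge2$, and let $\chi$ be a non-trivial Dirichlet character modulo $M$ with $\chi(-1)=(-1)^n$. There is a class $[c_\chi]\in H^{n-1}(Y(K(M)),\C)$ with the following properties.
\begin{enumerate}
\item Its restriction to $\Gamma_n(M)$ is non-zero. This restriction is multiplied by $\chi(a)$ under any $\gamma\in\SL_n(\Z)$ whose first row is congruent to $(a,0,\dots,0)$ modulo $M$.
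\item For $\ell\nmid M$, it is an eigenclass for $T_{\ell,k}$ with eigenvalue $\ell^k\binom{n-1}{k}_\ell+\chi(\ell)\binom{n-1}{k-1}_\ell$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}(2)]
Choose a prime $q\ne p$ and a character $\chi$ modulo $q$ of the required parity whose order is not a power of $p$. The eigenvalues of $[c_\chi]$ occur in the complexification of the finitely generated group $H^{n-1}(Y(K(q)),\Z)$. Their reductions at a prime above $p$ therefore occur in $H^{n-1}(Y(K(q)),\F)$. By the $q$-binomial theorem, the left side of $(\star)$ is
\[
(1-\overline{\chi}(\ell)X)\prod_{m=1}^{n-1}(1-\ell^mX),
\]
where $\overline{\chi}$ is the reduction of $\chi$. So the attached representation is $\overline{\chi}\oplus\omega\oplus\dots\oplus\omega^{n-1}$. Inertia at $q$ does not act on it by scalars, whereas it does on every twist of $1\oplus\omega\oplus\dots\oplus\omega^{n-1}$.
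\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}(2)]
By Proposition~\ref{prop:eis}(1), the restrictions of the $[c_\chi]$ for distinct $\chi$ are linearly independent. Hence
\begin{equation}\label{eq:lower}
\dim H^{n-1}(\Gamma_n(M),\F_p)\ge\dim H^{n-1}(\Gamma_n(M),\C)\ge\tfrac12\varphi(M)-1.
\end{equation}
For $k\ge2$, the principal congruence subgroup of level $p^k$ in $\SL_n(\Z_p)$ is uniform, so its $i$th cohomology with coefficients in $\F_p$ has dimension $\binom{n^2-1}{i}$~\cite{Lazard}. By~\eqref{eq:ss2} and Theorem~\ref{thm:rank}(2), for $d\le n-1$,
\begin{equation}\label{eq:upper}
\dim H^d(\Gamma_n(Np^k),\F_p)\le\sum_{j=0}^d\binom{n^2-1}{d-j}\dim\Htw^j_n(\F_p).
\end{equation}
The terms with $j\le n-2$ are finite. Comparing with~\eqref{eq:lower} as $k\to\infty$ shows that $\Htw^{n-1}_n(\F_p)$ is infinite. By Lemma~\ref{lem:finite}, the action on it is non-trivial. The same statements hold for its dual.
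\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eis}]
Identify $X$ with the positive definite symmetric matrices $Q$, on which $\gamma$ acts by ${}^t\gamma^{-1}Q\gamma^{-1}$. For $v\in\R^n\smallsetminus\{0\}$, let $\eta_v$ be the pullback, under $Q\mapsto y=Qv$, of the closed form
\[
(v\cdot y)^{-n}\sum_{i=1}^n(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n.
\]
Then $\eta_{cv}=c^{-n}\eta_v$ and $\gamma^*\eta_{\gamma v}=(\det\gamma)^{-1}\eta_v$. Put $\eta_0=0$. For a locally constant, compactly supported function $f$ on $(\Af)^n$ with integral zero, define a form on $X\times\GL_n(\Af)$ by
\[
E_f(Q,x)=|\det x|^{-1}\lim_{t\to\infty}\sum_{v\in\Q^n,\ \|v\|\le t}f(x^{-1}v)\,\eta_v.
\]

The function $v\mapsto f(x^{-1}v)$ is supported on a lattice, is periodic under a sublattice, and sums to zero over a period. Group the terms into translates of one period. Each group is $O(\|v\|^{-n-1})$, locally uniformly on $X$ and with all derivatives, so the grouped series converges absolutely. The groups cut by the sphere of radius $t$ contribute $O(t^{-1})$. Hence the limit exists and does not depend on the norm.

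It follows that $E_f$ is closed and invariant under $\GL_n(\Q)^+$. Right translation by $g$ takes $E_f$ to $E_{gf}$, where $(gf)(v)=|\det g|^{-1}f(g^{-1}v)$. Also $E_{cf}=E_f$ for scalar matrices $c\in\Q^\times_{>0}$.

Let $f(v)=\chi(v_1)$ on $\Zhat^n$, and let $f$ vanish elsewhere. Define $[c_\chi]$ to be the class of $E_f$. The transformation rule in (1) follows from $f(\gamma v)=\chi(a)f(v)$.

For (2), let $f'$ be $f$ multiplied by the characteristic function of $v_\ell\in\ell\Z_\ell^n$. Counting the subspaces of codimension $k$ in $\F_\ell^n$ which contain a given vector, we get
\[
T_{\ell,k}f=\ell^k\left(\binom{n-1}{k}_{\!\ell}f+\ell^{n-k}\binom{n-1}{k-1}_{\!\ell}f'\right).
\]
The rational scalar matrix $\ell$ takes $f$ to $\ell^n\chi(\ell)^{-1}f'$. So $E_{f'}=\ell^{-n}\chi(\ell)E_f$, and (2) follows.

It remains to prove the non-vanishing. Write $v=(v_1,v')$. For $u\in\R^{n-1}$, let $Q_u$ be the quadratic form $s^2+|v'|^2$, where $s=v_1+u\cdot v'$. This defines a map from the torus $(\R/M\Z)^{n-1}$ to $\Gamma_n(M)\backslash X$. We have $Q_uv=(s,v'+su)$, and evaluating a determinant shows that $\eta_v$ pulls back to
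\[
\frac{s^{n-2}(s^2-|v'|^2)}{(s^2+|v'|^2)^n}\,du.
\]
If $v'=0$, this is $v_1^{-n}\,du$. If $v'\ne0$, the coefficient is the derivative in $s$ of
\[
-\frac1{n-1}\left(\frac{s}{s^2+|v'|^2}\right)^{n-1},
\]
so its integral over $s\in\R$ is zero.

By the absolute convergence of the grouped series, we may sum over $v_1$ first. For fixed $v'\ne0$, sum over $v_1$ in one class modulo $M$ and integrate over the torus. The result unfolds to a multiple of this integral over $\R$, and so vanishes. The period of $E_f$ over the torus is therefore
\[
M^{n-1}\sum_{m\ne0}\chi(m)m^{-n}=2M^{n-1}L(n,\chi),
\]
which is non-zero by the Euler product.
\end{proof}

\subsection{Consequences for classical cohomology groups}
The inequalities~\eqref{eq:lower} and~\eqref{eq:upper} locate the first degree in which mod-$p$ Betti numbers grow in a $p$-power tower.

\begin{corr}
Let $n\ge2$. As $k\to\infty$, the dimension of $H^d(\Gamma_n(Np^k),\F_p)$ is bounded if $d\le n-2$ and unbounded if $d=n-1$.
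\end{corr}

The proof of~\eqref{eq:upper} gives the same boundedness for any $G$ as in Theorem~\ref{thm:rank} and any $d<r$, with $K^p$ fixed and $K_p$ running over uniform subgroups. By comparison, the bounds of~\cite{ABFG} in degrees $d\le n-2$ are sublinear in the index, though they apply to much more general sequences of subgroups.

\subsection{Relation to the real rank}
The examples $G=\SL_{r+1}$ show that the range $d<r$ in Theorem~\ref{thm:rank}(2) is optimal as a function of $r$. For a particular group it may be possible to go further, and it is natural to ask whether $r$ can be replaced by the real rank of $G$. The theorem answers this when the two ranks agree. We do not prove it otherwise, and our method says nothing about anisotropic groups, where the case $d=1$ is closely tied to Serre's congruence subgroup conjecture. For Hilbert modular varieties, Pan~\cite{Pan} has obtained restrictions on completed cohomology with $\Q_p$-coefficients in this larger range.

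\begin{thebibliography}{ABFG}

\bibitem[ABFG]{ABFG} M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk, D.~Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.

\bibitem[Abr]{Abr} P.~Abramenko, \emph{Twin buildings and applications to $S$-arithmetic groups}, Lecture Notes in Math. 1641, Springer, 1996.

\bibitem[Ash]{Ash} A.~Ash, \emph{Galois representations attached to mod $p$ cohomology of $\GL(n,\Z)$}, Duke Math. J. 65 (1992), 235--255.

\bibitem[ANP]{ANP} G.~Avramidi, T.~T.~Nguyen-Phan, \emph{Flat cycles in the homology of $\Gamma\backslash\SL_m\R/\mathrm{SO}(m)$}, arXiv:1205.5016.

\bibitem[BaS]{BS} U.~Bader, R.~Sauer, \emph{Higher property T and below-rank phenomena of lattices}, arXiv:2511.20192.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

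\bibitem[BCG]{BCG} N.~Bergeron, P.~Charollois, L.~Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020), 311--379.

\bibitem[Bor]{Borel} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate Texts in Math. 126, Springer, 1991.

\bibitem[BoS]{BoS} A.~Borel, J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem[Cal]{Cal} F.~Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015), 3149--3191; arXiv:1311.5190.

\bibitem[CE]{CE} F.~Calegari, M.~Emerton, \emph{Hecke operators on stable cohomology}, arXiv:1311.5183. See also \emph{Homological stability for completed homology}, Math. Ann. 364 (2016), 1025--1041.

\bibitem[Hil]{Hill} R.~Hill, \emph{On Emerton's $p$-adic Banach spaces}, Int. Math. Res. Not. (2010), 3588--3632.

\bibitem[Iwa]{Iwasa} R.~Iwasa, \emph{Homology pro stability for Tor-unital pro rings}, arXiv:1610.04998.

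\bibitem[Laz]{Lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Nor]{Nori} M.~Nori, \emph{Some Eisenstein cohomology classes for the integral unimodular group}, Proc. ICM (Z\"urich, 1994), Birkh\"auser, 1995, 690--696.

\bibitem[Pan]{Pan} L.~Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[PR]{PR} V.~Platonov, A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976), 107--161.

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Stable cohomology of congruence subgroups}, arXiv:2203.01697.

\bibitem[Sch]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945--1066.

\bibitem[Scz]{Sczech} R.~Sczech, \emph{Eisenstein group cocycles for $\GL_n$ and values of $L$-functions}, Invent. Math. 113 (1993), 581--616.

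\bibitem[Sus]{Suslin} A.~A.~Suslin, \emph{Stability in algebraic $K$-theory}, in Algebraic $K$-theory, Part I (Oberwolfach, 1980), Lecture Notes in Math. 966, Springer, 1982, 304--333.

\bibitem[Wan]{Wang} K.~Wang, \emph{Periodic families in the homology of $\GL_n(\F_2)$}, arXiv:2601.12431.

\end{thebibliography}

\end{document}
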